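\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\calT}{\mathcal T}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calM}{\mathcal M}
\newcommand{\bT}{\mathbf T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Optimal relaxation of the flow of triods]{Optimal relaxation of the flow of triods and networks by the vector-valued Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

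\begin{abstract}
We prove that well-prepared solutions of the vector-valued parabolic Allen--Cahn equation stay within $L^1$ distance $O(\ep)$ of the partition defined by any smooth triod, or network with triple junctions, that moves by curvature. This rate is optimal. For three nondegenerate wells, the only structural assumption is the strict triangle inequality for the surface tensions. When the minimizing connections are unique we also find the equation for the displacement of order $\ep$: each junction feels a drag whose coefficient is its renormalized energy. As a consequence, the usual glued ansatz is in general not a uniform approximation.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the accuracy with which the vector-valued Allen--Cahn equation reproduces the motion of triods by curvature. In a smooth bounded domain $\Omega\subset\rr^2$ we consider
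\begin{equation}\label{AC}
\partial_tu_\ep-\Delta u_\ep+\frac{\nabla W(u_\ep)}{\ep^2}=0,\qquad u_\ep(\cdot,0)=\psi_\ep,\qquad u_\ep|_{\partial\Omega}=\phi_\ep,
\end{equation}
where $u_\ep$ takes values in $\rr^m$ and $W\ge0$ has finitely many zeros.

For a scalar double well, convergence to mean curvature flow is classical \cite{Ch,dMS,Il}. Fischer, Laux and Simon \cite{FLS} gave a short proof of the optimal rate $O(\ep)$ in $L^1$.

For three wells, stationary triple junctions were constructed in \cite{BGS} under symmetry assumptions and in \cite{AG,SS} without them. Bronsard and Reitich \cite{BR} derived formally that the interfaces of \eqref{AC} move by curvature and meet at the angles given by Herring's condition; see \cite{BR,MNT} for the existence of this flow. S\'aez Trumper \cite[Theorem 2.1]{ST} stated that $\sup|u_\ep-v_\ep|\to0$, where $v_\ep$ is obtained by gluing one-dimensional profiles and a stationary triple junction along a given moving triod. Laux and Simon \cite{LS} proved convergence to a weak solution, assuming that the energies converge at positive times. Laux and Takasao \cite{LT} obtained a Brakke flow unconditionally for a specially designed, $\ep$-dependent potential. For a general fixed potential, Dai, Fu, Wang and Wang \cite{DFWW} extended the elliptic theory of Bethuel \cite{Be} and found an evolution law for the limiting energy measure, which they do not identify with the motion of the phases.

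The closest result to ours is due to Fischer and Marveggio \cite{FM}. In dimensions two and three, they proved convergence to a smooth multiphase flow at the rate $O(\ep^{1/2})$ in $L^1$. They assume equal surface tensions and a structural condition which, as they point out, excludes $C^2$ potentials with nondegenerate wells. They expect the rate $O(\ep)$ for suitable data and leave it open.

We prove the rate $O(\ep)$ for planar networks and general potentials (Theorem \ref{main}). We assume no symmetry, no uniqueness or nondegeneracy of the connections, and nothing about stationary triple junctions. In Theorem \ref{drag} we go one order further and show that, for optimally prepared data, Herring's condition acquires a drag term of order $\ep$. This term moves the interfaces by a distance comparable to their width. Hence the uniform approximation stated in \cite{ST} cannot hold in general, and Corollary \ref{cor2} gives a counterexample.

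We use a relative energy in the spirit of \cite{FLS,FHLS,FM}, and the paired calibrations of Lawlor and Morgan \cite{LM}. There are two new ingredients. First, each arc is calibrated separately, by a field that is singular at the junctions, and the resulting error is controlled by a blow-up argument. Second, a junction carries relative energy of order $\ep$, so coercivity alone gives only the rate $\ep^{1/2}$. We instead show that the displacement solves a heat equation whose errors are \emph{linear} in the relative energy, and estimate it by duality.

Section \ref{not} contains the notation, the results, and the facts we quote. The theorems are proved in Sections \ref{pf1} and \ref{pf2}, and the corollaries in Section \ref{pfcor}. Section \ref{fin} lists some open questions.

\section{Notation and Results}\label{not}

Let $d_W$ be the distance on $\rr^m$ with length element $\sqrt{2W(u)}\,|du|$. We assume that $W\in C^{1,1}_{loc}(\rr^m;[0,\infty))$ satisfies:
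\begin{enumerate}
\item[(W1)] $W$ has finitely many zeros $c_j$, and $(u-c_j)\cdot\nabla W(u)\ge c|u-c_j|^2$ near $c_j$, with $c>0$;
\item[(W2)] $u\cdot\nabla W(u)\ge0$ for large $|u|$;
\item[(W3)] the numbers $d_W(c_j,c_l)$ are the edge lengths of a nondegenerate Euclidean simplex.
\end{enumerate}
Condition (W3) is the admissibility condition of \cite{FHLS}. It holds if all surface tensions are equal. For three wells it is the strict triangle inequality, which is necessary for three arcs with distinct tangents to balance at a junction.

A \emph{network} $\calT(t)$, $0\le t\le T$, consists of finitely many smooth families of embedded arcs $\gamma^i:[0,1]\times[0,T]\to\overline\Omega$, which meet each other and $\partial\Omega$ only at their ends. Each end is, for all times, either a \emph{junction} $O(t)\in\Omega$ where exactly three arcs end, or a point where a single arc meets $\partial\Omega$ transversally. The boundary points may move. We suppose that there is at least one junction. Let $u_0(\cdot,t)$ be equal to a zero of $W$ on each component of $\Omega\setminus\calT(t)$, with different values $c_i^-$, $c_i^+$ on the two sides of $\gamma^i$. Set $\sigma_i=d_W(c_i^-,c_i^+)$.

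We denote by $s$, $\tau_i$, $n_i=\tau_i^\perp$ and $\kappa_i$ the arclength, tangent, normal and curvature of $\gamma^i$. Thus $\partial_s\tau_i=\kappa_in_i$, and $c_i^+$ is the value on the side of $n_i$. Near a given junction we always orient the three arcs away from it and measure $s$ from it. We assume that $\calT$ moves by curvature with Herring's condition:
\begin{equation}\label{flow}
\partial_t\gamma^i\cdot n_i=\kappa_i,\qquad \sum\sigma_i\tau_i=0\quad\text{at each junction}.
\end{equation}

We also use the following notation.
\begin{itemize}
\item $r$ is the distance to the nearest junction, $d$ is the distance to $\calT(t)$, and $\nu$ is the outer normal of $\Omega$. The time derivative along the normal motion of an arc is $\partial_t^\perp$. We fix $\eta\in C_c^\infty((-3,3);[0,1])$, even, with $\eta=1$ on $[-2,2]$.
\item The energy density, the energy and the weighted length are
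\[
e=e_\ep(u)=\frac\ep2|\nabla u|^2+\frac{W(u)}\ep,\qquad E=E_\ep(u)=\int_\Omega e,\qquad L(t)=\sum\sigma_i\,\mathrm{length}(\gamma^i).
\]
\item We prolong the arcs slightly across $\partial\Omega$ and use normal coordinates $x=\gamma^i(s)+zn_i(s)$. Functions on an arc are extended so as to be independent of $z$. Let $\ell_i(s,t)$ be smooth, equal to $s$ near a junction end, positive elsewhere, and with $|\partial_s\ell_i|\le1$. For a small fixed $\beta>0$ put
\[
\omega_i=z/\ell_i,\qquad \calC_i=\{x\in\Omega:|\omega_i|<3\beta\},\qquad \chi_i=\eta(\omega_i/\beta).
\]
The $\calC_i$ are disjoint Lipschitz domains, conical at the junctions, and $|\nabla\chi_i|+|\partial_t\chi_i|\le C/r$. Let $\omega=\min(|\omega_i|,\beta)$ in $\calC_i$ and $\omega=\beta$ elsewhere. Let $S=\Omega\setminus\bigcup_i\{|\omega_i|\le\beta\}$.
\item We fix $f_i:\rr^m\to[0,\sigma_i]$, $1$-Lipschitz for $d_W$, with $f_i(c_i^-)=0$, $f_i(c_i^+)=\sigma_i$, and constant near every other well. To construct it, project the simplex in (W3) on the line through the edge $c_i^-c_i^+$. Every other edge is strictly shortened, so the resulting values can be prescribed on small balls around the other wells. Then take a Lipschitz extension and truncate. Reversing the arc replaces $f_i$ by $\sigma_i-f_i$.
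\item For a map $u$, let $F_i=f_i(u)-f_i(u_0)$ in $\calC_i$ and $F_i=0$ elsewhere. With $w_i=e^{\kappa_iz}(1-\kappa_iz)^{-2}$, define
\[
a_i(s)=\int\chi_iw_iF_i\,(1-\kappa_iz)\,dz,\qquad\text{so that}\quad\int g\,a_i\,ds=\int_\Omega\chi_iw_i\,g\,F_i\,dx
\]
for every $g=g(s)$. The number $-a_i/\sigma_i$ measures the normal displacement of the transition layer. The weight $w_i=1+O(z)$ is a technical convenience.
\item Let $\zeta_i\in C^2(\rr;\rr^m)$ tend exponentially to $c_i^\pm$ at $\pm\infty$, with $\zeta_i'$ and $\zeta_i''$ decaying exponentially. As in \cite{ST}, the boundary values are those of
\begin{equation}\label{phi}
\phi_\ep=u_0+\sum\chi_i\,\big(\zeta_i(z/\ep)-u_0\big).
\end{equation}
We always assume that $0<\ep\le1$ and that
\begin{equation}\label{data}
|\psi_\ep|+\ep|\nabla\psi_\ep|\le C_0,\qquad \psi_\ep=\phi_\ep(\cdot,0)\ \text{ on }\partial\Omega.
\end{equation}
\end{itemize}
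Constants $c,C$ may depend on $W$, $\Omega$, $\calT$, $\zeta_i$ and $C_0$, but not on $\ep$, $t$ or $\psi_\ep$.

\begin{teo}\label{main}
Assume (W1)--(W3), \eqref{flow} and \eqref{data}. Then the solution of \eqref{AC} satisfies
\[
\sup_{0\le t\le T}\Big(\|u_\ep-u_0\|_{L^1(\Omega)}+|E_\ep(u_\ep)-L|\Big)\le CN_0,
\]
where $N_0=\ep+\|\psi_\ep-u_0(\cdot,0)\|_{L^1(\Omega)}+\big(E_\ep(\psi_\ep)-L(0)\big)_+$.
\end{teo}

In particular, convergence of the data and of their energies implies convergence on all of $[0,T]$. We call $\zeta_i$ a \emph{minimizing connection} if $\int_\rr e_1(\zeta_i)=\sigma_i$. Such connections exist by the strict triangle inequality \cite{MS}, and they decay exponentially by (W1).

\begin{cor}\label{cor1}
If the $\zeta_i$ are minimizing connections, there are data with $N_0=O(\ep)$. For all such data and all $t\in[0,T]$,
\[
c\,\ep\le\|u_\ep-u_0\|_{L^1(\Omega)}\le C\ep.
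\]
Moreover, $u_\ep\to u_0$ locally uniformly in $\{(x,t)\in\Omega\times(0,T]:x\notin\calT(t)\}$.
\end{cor}

For the next order we assume:
\begin{enumerate}
\item[(W4)] each $\zeta_i$ is the only minimizing connection from $c_i^-$ to $c_i^+$ up to translation, and it is normalized by $\int z|\zeta_i'|^2dz=0$.
\end{enumerate}
Let $\bar\phi$ be the map \eqref{phi} built with $\ep=1$ and $\ell_i=s$ on the three tangent half-lines at a junction $O$. A \emph{junction profile} is a Lipschitz map $U:\rr^2\to\rr^m$ such that $U-\bar\phi$ and its gradient decay exponentially. The \emph{junction energy} is
\[
e_O=\inf_U\calE(U),\qquad \calE(U)=\lim_{\varrho\to\infty}\Big(\int_{B_\varrho}e_1(U)-\varrho\sum\sigma_i\Big).
\]
It does not depend on time, because the half-lines at time $t$ are those at time $0$ turned by a rotation $\mathcal R(t)$. Given profiles $U_O$ at time $0$, the ansatz of \cite{ST} is
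\begin{equation}\label{v}
v_\ep=(1-\theta)\phi_\ep+\theta\,U_O\Big(\frac{\mathcal R(t)^{-1}(x-O(t))}\ep\Big),\qquad\theta=\eta(r/\ep^{3/4}),
\end{equation}
where $O$ is the nearest junction.

A family $g=(g_i(s,t))$ of smooth functions is a \emph{test family} if $g_i=0$ at the boundary ends and if, at each junction, $g_i=X_O\cdot n_i$ for some vector $X_O(t)$ independent of $i$.

\begin{teo}\label{drag}
Assume in addition (W4). Then each $e_O$ is finite, and there are data with
\begin{equation}\label{opt}
\|\psi_\ep-\phi_\ep(\cdot,0)\|_{L^1(\Omega)}=o(\ep),\qquad E_\ep(\psi_\ep)\le L(0)+\ep\sum_Oe_O+o(\ep).
\end{equation}
For all such data the displacements $h_i^\ep=-a_i/(\ep\sigma_i)$ of $u_\ep$ are bounded in $L^\infty_tL^1_s$. If $g$ is a test family whose three derivatives $\partial_sg_i$ agree at each junction, then, uniformly in $t$,
\begin{equation}\label{lin}
\sum_i\sigma_i\int g_ih_i^\ep\,ds\,\Big|_t=\int_0^t\Big(\sum_i\sigma_i\int(\partial_t^\perp g_i+\partial_s^2g_i)h_i^\ep\,ds-\sum_Oe_O\,O'\cdot X_O\Big)dt'+o(1).
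\end{equation}
\end{teo}

Equation \eqref{lin} is the weak form of the linearized flow $\partial_t^\perp h=\partial_s^2h+\kappa^2h$ that results when Herring's condition is replaced by
\[
\sum\sigma_i\tau_i=\ep\,e_O\,O'(t).
\]
This has the form of the junction drag law used for grain boundaries (see \cite{ELM}), but here the coefficient may be negative.

\begin{cor}\label{cor2}
Identify $\rr^2$ with $\mathbb C$, let $c_1,c_2,c_3$ be the cube roots of unity, and let
\[
W(u)=\tfrac13(1-|u|^2)^2+\tfrac16|\overline u-u^2|^2,\qquad u_*(x)=\frac{\sum_je^{c_j\cdot x}c_j}{\sum_je^{c_j\cdot x}}.
\]
Then (W1)--(W4) hold and $e_O=\calE(u_*)=-\sqrt3/4$. Let $\calT$ be any triod satisfying \eqref{flow} with $O'\not\equiv0$. Define $v_\ep$ by \eqref{v} with $U_O=u_*$, in suitable orthogonal coordinates, and take $\psi_\ep=v_\ep(\cdot,0)$. Then
\[
\liminf_{\ep\to0}\ \ep^{-1}\|u_\ep-v_\ep\|_{L^1(\Omega\times(0,T))}>0,\qquad\liminf_{\ep\to0}\ \sup_{\Omega\times[0,T]}|u_\ep-v_\ep|>0.
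\]
\end{cor}

\begin{rem}
Up to a constant factor, which can be absorbed in $\ep$, this potential satisfies the hypotheses of \cite{ST}. The cut-offs along the arcs used there change $\phi_\ep$ and $v_\ep$ by exponentially small terms, which play no role in our proofs. So Corollary \ref{cor2} contradicts Theorem 2.1 of \cite{ST} (we refer to the arXiv version). The conclusion of \cite{ST} that the triod is the limiting interface remains true for smooth flows, by Corollary \ref{cor1}.
\end{rem}

We quote two known results.

\begin{lem}[Baldo \cite{Ba}]\label{baldo}
Let $\ep_k\to0$, and let $u_k$ be uniformly bounded with $e_{\ep_k}(u_k)$ bounded in $L^1_{loc}$. Then a subsequence converges in $L^1_{loc}$ to some $V\in BV_{loc}$ with values in $\{c_j\}$. Every weak limit of $e_{\ep_k}(u_k)\,dx$ dominates the measure $\mu_V$, defined as length on the jump set of $V$ weighted by the $d_W$-distance between the two traces.
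\end{lem}

\begin{lem}[see \cite{Mu}]\label{max}
The Hardy--Littlewood maximal operator $\calM$ is bounded on $L^p(\rr,|t|^\alpha dt)$ if $1<p<\infty$ and $-1<\alpha<p-1$.
\end{lem}

Finally, (W2) and the maximum principle give a unique bounded solution of \eqref{AC}. It lies in $W^{2,1}_2(\Omega\times(0,T))$ and is classical in the interior. The gradient estimate for the Dirichlet heat equation at scale $\ep$ gives
\begin{equation}\label{grad}
|u_\ep|+\ep|\nabla u_\ep|\le C.
\end{equation}

\section{Proof of Theorem \ref{main}}\label{pf1}

In the first three subsections the time is fixed, and $u$ is any Lipschitz map with $|u|\le C$ and $u=\phi_\ep$ on $\partial\Omega$. We write $f_i$ for $f_i(u)$, and omit the index $i$ when it is clear.

\subsection{The relative energy}
Define
\[
\tilde\xi_i=\Big(1-\frac{\omega_i^2}4\Big)n_i-\frac{\omega_i}2\,\partial_s\ell_i\,\tau_i,\qquad \xi_i=\chi_i\tilde\xi_i,\qquad q=e-\sum\xi_i\cdot\nabla f_i,\qquad Q=\int_\Omega q.
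\]
We have $\partial_\tau=(1-\kappa z)^{-1}\partial_s$, $\dv\tau=0$ and $\dv n=-k$, where $k=\kappa/(1-\kappa z)$. It follows that
\begin{equation}\label{xi}
|\tilde\xi_i|\le1-\omega_i^2/16,\qquad\dv\tilde\xi_i=-\kappa_i+O(|z|+\omega_i^2).
\end{equation}
Indeed, near a junction the two singular terms $\mp z/(2s^2)$ cancel. For a half-line with $\ell=s$ the divergence is exactly zero. We further set
\[
\Theta=d_W(u,u_0),\qquad N=\ep+(E-L)_++\int_\Omega\Theta,\qquad R=Q+N,\qquad J=\sum\int F_i\,\tilde\xi_i\cdot\nabla\chi_i,
\]
and denote the stress tensor by $\bT=e\,\mathrm{Id}-\ep\nabla u^{\mathsf T}\nabla u$. Note that $|F_i|\le\Theta$ and $|J|\le C\int_S\Theta/r$.

At almost every point, $|\partial_vf_i|\le\sqrt{2W(u)}\,|\partial_vu|$ for all directions $v$. So there is a vector $p_i\in\rr^m$ with $|p_i|^2\le2W(u)$ and $\partial_vf_i=p_i\cdot\partial_vu$ for all $v$. For solutions of \eqref{AC} we include space-time directions $v$. In particular $|\nabla f_i|\le e$.

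\begin{lem}\label{point}
We have $\omega^2e\le16q$, so that $e\le Cq$ on $S$. In $\calC_i$,
\begin{equation}\label{coer}
\ep|\partial_\tau u|^2+\ep^{-1}|\ep\partial_nu-p_i|^2\le2(e-\partial_nf_i)\le Cq.
\end{equation}
If $\varphi\in\rr$ and $M$ is a matrix with $M_{nn}=0$, then in $\calC_i$
\begin{equation}\label{Y}
\varphi e+M:\bT=Y\cdot\nabla f_i+O\big((|\varphi|+|M|)q\big),\qquad Y=(\varphi+M_{\tau\tau})n-(M_{\tau n}+M_{n\tau})\tau.
\end{equation}
\end{lem}
\begin{proof}
The first claim follows from \eqref{xi}, and the first inequality in \eqref{coer} from expanding the square. The second is clear on $S$. Elsewhere $\chi_i=1$, and
\[
e-\partial_nf\le q+\omega^2e+\omega|\partial_\tau f|,\qquad|\partial_\tau f|^2\le e^2-(\partial_nf)^2\le2e(e-\partial_nf).
\]
Young's inequality completes the proof of \eqref{coer}. By \eqref{coer}, $\bT_{\tau\tau}=\partial_nf+O(q)$ and $\bT_{\tau n}=-\partial_\tau f+O(q)$. This gives \eqref{Y}.
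\end{proof}

For a bounded field $Y$ on $\calC_i$ with $|\nabla Y|\le C/r$, the divergence theorem reads
\begin{equation}\label{ibp}
\int\chi_iY\cdot\nabla f_i=\sigma_i\int_{\gamma^i}Y\cdot n_i-\int F_i\dv(\chi_iY)+\int_{\partial\Omega}\chi_iF_i\,Y\cdot\nu.
\end{equation}
By transversality, $\int_{\partial\Omega}|F_i|\le C\ep$.

We shall need to move the junctions. For a family $y=(y_O)$ of small vectors, deform $\calT$ and $u_0$ by the map $\Phi_y(x)=x+\sum_O\eta(|x-O|/r_0)\,y_O$, where $r_0$ is small and fixed. Objects built on the deformed network carry a superscript $y$, and we put $R^y=Q^y+N+|y|^2$.

\begin{lem}\label{basic}
Let $Z$ be the set of points of any $\calC_i$ at which $u$ lies in a small fixed neighbourhood of a well other than $c_i^\pm$. For small $y$ and $\varrho$ the following hold, the superscript $y$ being understood on everything except $E$, $L$ and $N$:
\begin{gather}
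\int_S\Theta+|Z|\le CR^2,\qquad\int_{S\cap\{r>\varrho\}}\frac\Theta r\le C\min\Big(R,\frac{R^2}\varrho\Big),\label{far}\\
\int_{\{r<\varrho\}}e\le Q+C\varrho,\qquad\int_{\{2\varrho<r<4\varrho\}}\frac{\omega\Theta}r\le C\int_{\{\varrho<r<8\varrho\}}\Big(q+\one_S\frac\Theta r\Big),\label{hardy}\\
Q=E-L+J+O(N+|y|^2).\label{QJ}
\end{gather}
If $N\le1$, then also $Q\le C(N+|y|^2)^{1/2}$.
\end{lem}
\begin{proof}
Outside discs of radius $C|y|$ around the junctions, $u_0=u_0^y$ on $S^y$ and $u_0\in\{c_i^\pm\}$ on $\calC_i^y$. Hence $\int_S\Theta\le N+C|y|^2$. On $S$ we have $|\nabla\Theta|\le e\le Cq$, and the components of $S$ are uniformly Lipschitz. The embedding $W^{1,1}\subset L^2$ gives $\|\Theta\|_{L^2(S)}\le CR$. By (W1), $\Theta\le C(W(u)+\Theta^2)$, so $\int_S\Theta\le C(\ep Q+R^2)\le CR^2$.

To bound $|Z|$, apply the same embedding on $\calC_i$ to $\varphi(u)$, where $\varphi$ is a bump function around the other wells, supported where $f_i$ is locally constant. Here $|\nabla\varphi(u)|\le Cq$ and $\int_{\calC_i}\varphi(u)\le C(N+|y|^2)$. Since $\Theta$ is bounded, $\int_S\Theta/r\le C(\int_S\Theta)^{1/2}$. This proves \eqref{far}.

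For the first part of \eqref{hardy}, multiply $e=q+\sum\xi_i\cdot\nabla f_i$ by $\eta(r/\varrho)$, integrate by parts, and use $|\dv\xi_i|\le C/r$. For the second, on each normal segment near a junction we have
\[
2\int|z|\chi\Theta\,dz\le\int z^2|\partial_z(\chi\Theta)|\,dz\le Cs^2\int\big(q+\one_S\Theta/r\big)\,dz.
\]
Divide by $s^2$ and integrate in $s$.

By \eqref{ibp},
\[
Q^y=E-L^y+J^y+\sum\int\chi_i^yF_i^y\dv\tilde\xi_i^y+O(\ep).
\]
Let $h_i=(\Phi_y-\mathrm{id})\cdot n_i$. Herring's condition gives $L^y=L-\sum\sigma_i\int\kappa_ih_i+O(|y|^2)$. Split $F_i^y$ into $f_i(u)-f_i(u_0)$, which contributes $O(N)$, and $f_i(u_0)-f_i(u_0^y)$. Outside the discs above, the latter equals $\pm\sigma_i$ on a strip of signed width $h_i+O(|y|^2)$ and vanishes elsewhere. On this strip $\dv\tilde\xi_i^y=-\kappa_i+O(|y|+|y|^2/r^2)$ by \eqref{xi}. Its contribution is therefore $-\sigma_i\int\kappa_ih_i+O(|y|^2)$. The linear terms cancel, and \eqref{QJ} follows. The last claim follows from \eqref{QJ} and $|J|\le C(\int_S\Theta)^{1/2}$.
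\end{proof}

In particular, for $y=0$, the density $\hat q=q+\Theta+\one_S\Theta/r$ satisfies $\int_\Omega\hat q\le CR$.

\subsection{Blow-up at the junctions}
We show that $Q$ can be much larger than $N$ only if a junction is displaced. Let $\bar u_O$ be the conical partition tangent to $u_0$ at $O$.

\begin{lem}\label{blow}
Consider sequences $\ep_k,t_k,u_k,y_k$ such that $N_k+|y_k|^2=o(\lambda_k)$, where $\lambda_k=Q^{y_k}(u_k)$. Then $\lambda_k\to0$. Along a subsequence $t_k$ converges and, at every junction,
\[
u_k\big(O(t_k)+y_{k,O}+\lambda_k\,\cdot\,\big)\to\bar u_O(\cdot-\bar y_O)\quad\text{in }L^1_{loc}(\rr^2).
\]
Here $c\le\max_O|\bar y_O|\le C$, with constants independent of the sequence. Moreover,
\begin{equation}\label{tight}
\lim_{A\to\infty}\limsup_{k\to\infty}\ \lambda_k^{-1}\int_{\{r^{y_k}>A\lambda_k\}}q^{y_k}=0.
\end{equation}
\end{lem}
\begin{proof}
Since $\lambda_k\le2E\le C(1+N_k)$, we have $N_k+|y_k|^2\to0$. Then $\lambda_k\to0$ by Lemma \ref{basic}. The rescaled maps have parameter $\ep_k/\lambda_k\to0$, and locally bounded energy by \eqref{hardy}. By Lemma \ref{baldo} they converge to partitions $V=V_O$.

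From now on $\xi_i$, $F_i$, $\omega$, $\Theta$, $S$, $Z$ and $J_V$ refer to $V$ and to the tangent half-lines. Let $q_V=\mu_V-\sum\xi_i\cdot\nabla f_i(V)$, so that $16q_V\ge\omega^2\mu_V$. Lower semicontinuity, \eqref{QJ} and the tail bound in \eqref{far} give
\begin{equation}\label{chain}
\sum_Oq_V(\rr^2)\le1\le\sum_OJ_V.
\end{equation}
The rescaled densities $q^{y_k}$ have a finite weak limit. Hence \eqref{far} and \eqref{hardy} also give
\begin{equation}\label{limtail}
\int_S\Theta+|Z|<\infty,\qquad\lim_{\varrho\to\infty}\int_{\{2\varrho<r<4\varrho\}}\frac{\omega\Theta}r=0.
\end{equation}

Fix a junction. Since $\sum\sigma_in_i=0$, we can assign points $\Xi(c_j)\in\rr^2$ to its three wells so that $\Xi(c_i^+)-\Xi(c_i^-)=\sigma_in_i$. They form a triangle congruent to a face of the simplex in (W3). Define $\Xi$ at the other wells by orthogonal projection on the plane of that face; this strictly shortens all other edges. Thus $\mu_V-\dv\Xi(V)\ge0$. Equality holds only if almost every interface of $V$ separates some pair $c_i^-,c_i^+$ and has normal $n_i$.

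Let $\theta_\varrho=\eta(r/\varrho)$. Using $\sum\xi_i\cdot\nabla f_i(\bar u_O)=\dv\Xi(\bar u_O)$ and integrating by parts, we obtain
\begin{align*}
\int\theta_\varrho\,d\big(\mu_V-\dv\Xi(V)\big)={}&\int\theta_\varrho\,dq_V-\sum\int\theta_\varrho F_i\dv\xi_i\\
&-\int\nabla\theta_\varrho\cdot\Big(\sum F_i\xi_i-\Xi(V)+\Xi(\bar u_O)\Big).
\end{align*}
On $\calC_i\setminus Z$ we have $\Xi(V)-\Xi(\bar u_O)=F_in_i$. So the last bracket is $O(\omega\Theta+\one_Z)$, and the last integral tends to zero by \eqref{limtail}. Since $\dv\tilde\xi_i=0$, we conclude that
\[
0\le\big(\mu_V-\dv\Xi(V)\big)(\rr^2)=q_V(\rr^2)-J_V.
\]
Sum over $O$ and compare with \eqref{chain}: all these inequalities are equalities. In particular $\sum_Oq_V(\rr^2)=1$, which implies \eqref{tight}.

Equality also shows that the other phases have no perimeter, so they are absent. Moreover, $\nabla\Xi(V)$ is a symmetric nonnegative matrix of measures, since its densities are $\sigma_in_i\otimes n_i$. Thus $\Xi(V)$ is the gradient of a convex function. By \eqref{limtail} it takes each of its three affinely independent values. The convex function is therefore a maximum of three affine functions, which means that $V=\bar u_O(\cdot-\bar y_O)$ for some $\bar y_O$.

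On $S$ this translate differs from $\bar u_O$ only where $r\le C|\bar y_O|$, so $J_V\le C|\bar y_O|$. One of its half-lines has length at least $c|\bar y_O|$ in $\{\omega\ge c\}$, so $q_V(\rr^2)\ge c|\bar y_O|$. The bounds on $\bar y$ now follow from \eqref{chain}.
\end{proof}

The displacement of a junction can be read from the vector
\[
\mathbf m_O(\lambda)=\sum_in_i(O)\int\eta(s/r_0)\,\lambda^{-1}e^{-s^2/4\lambda^2}a_i(s)\,ds,
\]
where the sum is over the three arcs ending at $O$.

\begin{prop}\label{static}
\begin{enumerate}
\item[(i)] $E-L\ge-CN$. If $N$ is small, there is $y$ with $Q^y+|y|^2\le CN$.
\item[(ii)] For each $\delta>0$ we have $R^2\le\delta N$ whenever $N$ is small enough.
\item[(iii)] For each $\delta>0$ there are $A$ and $C_\delta$ with $\int_{\{r>AR\}}\hat q\le\delta R+C_\delta N$.
\item[(iv)] For each large $K$ we have $R\le C_KN+C\max_O|\mathbf m_O(KR)|$, with $C$ independent of $K$.
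\end{enumerate}
\end{prop}
\begin{proof}
(i) We claim that there is $C_1$ with the following property: if $Q^y>C_1(N+|y|^2)$, then some $y'$ with $|y'-y|\le C_1Q^y$ satisfies $Q^{y'}\le Q^y/2$. Otherwise, counterexamples with $C_1=k$ form a sequence as in Lemma \ref{blow}. Take $y'=y_k+\lambda_k\bar y$. The part of $J^{y'}$ within distance $A\lambda_k$ of the shifted junctions is $o(\lambda_k)$, by the convergence in that lemma. Farther away, for large $A$, the support of $\nabla\chi_i^{y'}$ lies in $S^{y_k}$, and $u_0^{y'}=u_0^{y_k}$ on it. So the remaining part is $O(\lambda_k/A)$ by \eqref{far}. Thus $J^{y'}=o(\lambda_k)$, and \eqref{QJ} gives $Q^{y'}=o(\lambda_k)$, a contradiction.

For small $N$, iterate the claim starting from $y=0$. The process stops because $N>0$. At its end $|y|\le2C_1Q\le C\sqrt N$ and $Q^y\le CN$. Then $|J^y|\le CN$ by \eqref{far}, and \eqref{QJ} gives $E-L\ge-CN$. If $N$ is not small, this inequality is trivial.

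If one of (ii)--(iv) fails, the counterexamples satisfy $N_k=o(R_k)$. So Lemma \ref{blow} applies with $y_k=0$, and $R_k/\lambda_k\to1$. We reach a contradiction in each case.

(ii) The bound $\int\Theta\le R_k^2/\delta$ shows that each $\bar u_O(\cdot-\bar y_O)$ differs from $\bar u_O$ on a set of finite area. This forces $\bar y=0$.

(iii) The counterexamples, taken with $A=C_\delta=k$, contradict \eqref{tight} and \eqref{far}.

(iv) The functions $a_i(\lambda_ks)/\lambda_k$ are bounded by $Cs$ and converge in $L^1_{loc}$. Their limit is bounded by $C$ and equals $-\sigma_i\,\bar y_O\cdot n_i$ for $s\ge C$. Hence
\[
\lim_k\frac{\mathbf m_O(KR_k)}{R_k}=-\sqrt\pi\sum_i\sigma_i(\bar y_O\cdot n_i)n_i+O(1/K).
\]
The matrix $\sum\sigma_in_i\otimes n_i$ is positive definite. So for some $O$ and all large $K$ this limit has norm at least $c'>0$, with $c'$ independent of $K$. This contradicts the failure of (iv) with $C=2/c'$.
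\end{proof}

\subsection{The displacement controls the phases}

\begin{lem}\label{slice}
Suppose $N\le1$. Then the integral of $|a_i|$ over the prolongations of $\gamma^i$ is at most $C(\ep+R^2)$, and
\[
\int_\Omega\Theta\le C\Big(\sum\int_{\gamma^i}|a_i|\,ds+\ep+R^2\Big).
\]
\end{lem}
\begin{proof}
Fix $i$. Regard $\varphi=\sigma\one_{\{z>0\}}+\chi F$ as a function of $(s,z)\in\rr^2$; it takes values in $[0,\sigma]$. Put
\[
H(s)=\int\chi|F|\,dz,\qquad H_0(s)=\int\min(\varphi,\sigma-\varphi)\,dz.
\]
By (W1) and \eqref{far}, $\int H_0\le C(\int W(u)+|Z|+\int_S\Theta)\le C(\ep+R^2)$.

The derivative of $\varphi$ consists of $\chi\nabla f$, of $F\nabla\chi$, of a jump of mass $O(\ep)$ on $\partial\Omega$, and of an upward jump on the part of $\{z=0\}$ outside the arc. Since $|\partial_sf|\le2e\le2\partial_zf+Cq$, there is a positive measure $\mu$ of mass at most $CR$ such that
\begin{equation}\label{cone}
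|\partial_s\varphi|\le2\partial_z\varphi+\mu.
\end{equation}
Call $s$ \emph{good} if the negative variation of $\varphi(s,\cdot)$ is less than $\sigma/3$. By \eqref{cone}, the other values of $s$ have measure at most $\varrho:=CR$.

For good $s$, the set $\{\varphi<\sigma/3\}$ lies below the set $\{\varphi>2\sigma/3\}$. If $z_0$ separates them, then $|\varphi-\sigma\one_{\{z>z_0\}}|\le2\min(\varphi,\sigma-\varphi)$. Hence $H\le\sigma|z_0|+2H_0\le C(|a_i|+H_0)$. If $s$ lies beyond an end of the arc, then $z_0=0$ and $H\le2H_0$.

For $|s-s'|\le2\varrho$, \eqref{cone} gives $H(s)\le H(s')+CR$. For each $s$ that is not good, average over the good $s'\in(s,s+2\varrho)$, which have measure at least $\varrho$. On any half-line $I=(s_0,\infty)$ this yields
\[
\int_IH\le2\int_{I\cap\{\text{good}\}}H+CR^2.
\]
The same holds on half-lines $(-\infty,s_0)$. Both claims follow, since $|a_i|\le CH$ and $\Theta\le C(|F|+W(u)+\one_Z)$ in $\calC_i$.
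\end{proof}

\subsection{The equation for the displacement}
Now let $u=u_\ep$. By transversality there are smooth fields $\tilde n_i$ on $\overline{\calC_i}$, tangent to $\partial\Omega$, with $\tilde n_i\cdot n_i=1$. Given functions $G_i$ and a smooth field $X^0$ that vanishes near $\partial\Omega$, set
\begin{equation}\label{field}
X=X^0+\sum\chi_i\,(G_i-X^0\cdot n_i)\,\tilde n_i.
\end{equation}
This field is tangent to $\partial\Omega$. Where $\chi_i=1$, it equals the smooth field $X^0+(G_i-X^0\cdot n_i)\tilde n_i$, which we write as $G_in_i+\alpha_i\tau_i$.

Let $B$ be the field \eqref{field} with $G_i=\kappa_i$ and with a fixed $X^0$ such that $X^0(O)=O'$. We write $b_i$ for its $\alpha_i$. Since $O'\cdot n_i=\kappa_i$, the field $B$ is Lipschitz. Its flow transports $\calT$, including the ends. Put
\[
\dot u=\partial_tu+B\cdot\nabla u,\qquad D=\int_\Omega\ep|\dot u|^2.
\]
On $\partial\Omega$ we have $|\dot u|\le Ce^{-cd/\ep}$, because $\partial_tz+B\cdot\nabla z$ vanishes at the boundary ends.

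For a test family $g$, let $X$ be the field \eqref{field} with $G_i=e^{\kappa_iz}g_i$ and $X^0=\sum_O\eta(|x-O|/r_0)X_O$. Then $|X|\le C\|g\|_\infty$ and $|\nabla X|\le C\Lambda$, where
\[
\Lambda=\|g\|_\infty+\sum_i\one_{\calC_i}\Big(|\partial_sg_i|+\frac{|g_i(s)-g_i(0)|}s\Big).
\]
The difference quotient is included only near junction ends, and all norms are taken at fixed time.

\begin{lem}\label{dyn}
For every test family and almost every $t$,
\begin{gather}
\frac d{dt}\sum\int g_ia_i=\sum\int(\partial_t^\perp g_i+\partial_s^2g_i)a_i+O\Big(\int_\Omega\Lambda\hat q+\|g\|_\infty\sqrt{QD}+\ep\sup_{\partial\Omega}\Lambda\Big),\label{weak}\\
\frac d{dt}\Big(E-L-\sum\int\kappa_ia_i\Big)+\frac12D\le CR.\label{energy}
\end{gather}
\end{lem}
\begin{proof}
Equation \eqref{AC} gives $\dv\bT=-\ep\,\partial_tu\cdot\nabla u$. Testing with $X$, we get
\begin{equation}\label{mom}
\int\ep\dot u\cdot(X\cdot\nabla u)=\int\Big((B\cdot X)e+(\nabla X-X\otimes B):\bT\Big)+\int_{\partial\Omega}\ep(X\cdot\nabla u)\cdot\partial_\nu u.
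\end{equation}
For smooth scalar $\Psi$, with $\dot\Psi=\partial_t\Psi+B\cdot\nabla\Psi$, it also gives
\begin{equation}\label{loc}
\frac d{dt}\int\Psi e=\int\Big(\dot\Psi e+\Psi(\nabla B:\bT-\ep\,\partial_tu\cdot\dot u)-\ep\dot u\cdot(\nabla\Psi\cdot\nabla u)\Big)+\int_{\partial\Omega}\ep\Psi\,\dot u\cdot\partial_\nu u.
\end{equation}

We begin with the left side of \eqref{mom}. By Lemma \ref{point},
\[
\ep X\cdot\nabla u=\sum\chi_iw_ig_i\,p_i+O\big(\|g\|_\infty\sqrt{\ep q}\big).
\]
Since $B$ transports $u_0$, we have $p_i\cdot\dot u=\partial_tF_i+B\cdot\nabla F_i$ in $\calC_i$, as distributions. Hence
\begin{equation}\label{kin}
\begin{split}
\int\ep\dot u\cdot(X\cdot\nabla u)={}&\frac d{dt}\sum\int g_ia_i-\sum\int F_i\big(\partial_t(\chi wg)+\dv(\chi wgB)\big)\\
&+O\big(\|g\|_\infty\sqrt{QD}\big).
\end{split}
\end{equation}
The second sum equals $\sum\int a_i\,\partial_t^\perp g_i+O(\int\Lambda\hat q)$. The same computation applies to $X=B$, with $g=\kappa$.

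On the right side of \eqref{mom}, the boundary term is $O(\ep\sup_{\partial\Omega}\Lambda)$. This follows from \eqref{grad}, because $X$ is tangent to $\partial\Omega$ and vanishes at the boundary ends. Let $M=\nabla X-X\otimes B$. Where $\chi_i=1$, we have $M_{nn}=\partial_nG-\kappa G=0$. So \eqref{Y} applies with $\varphi=B\cdot X$ and
\begin{equation}\label{YX}
Y=(\partial_\tau\alpha\,n-\partial_n\alpha\,\tau)+(\kappa-k)(Gn+\alpha\tau)+(bG-\partial_\tau G)\tau.
\end{equation}
Elsewhere $e\le Cq$. The integrand is therefore $\sum\chi_iY_i\cdot\nabla f_i+O(\Lambda q)$ in all of $\Omega$.

The first bracket in \eqref{YX} is divergence free, so $\dv Y=-w\,\partial_s^2g+O(\Lambda)$. On the arc $Y\cdot n=\partial_s\alpha$. Moreover $\sum\sigma_i\int\partial_s\alpha_i=0$, by Herring's condition and because $\alpha_i=0$ at the boundary ends. Now \eqref{ibp} gives \eqref{weak}.

Taking $\Psi=1$ in \eqref{loc}, we find
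\begin{equation}\label{dE}
E'=-D+\int\ep\dot u\cdot(B\cdot\nabla u)+\int\nabla B:\bT+\int_{\partial\Omega}\ep\dot u\cdot\partial_\nu u.
\end{equation}
The boundary term is $O(\ep)$. Where $\chi_i=1$, we have $(\nabla B)_{nn}=0$. So \eqref{Y} applies with $\varphi=0$ and
\begin{equation}\label{YB}
Y=(\partial_\tau b\,n-\partial_nb\,\tau)-k(\kappa n+b\tau)-\partial_\tau\kappa\,\tau.
\end{equation}
Here $\sum\sigma_i\int Y\cdot n=\sum\sigma_i\int(\partial_sb-\kappa^2)=L'$. By \eqref{ibp}, $\int\nabla B:\bT=L'+O(R)$. Together with \eqref{kin} for $B$ and Young's inequality, this proves \eqref{energy}.
\end{proof}

\subsection{Conclusion}
We first prove
\begin{equation}\label{goal}
\sup_{[0,T]}N+\int_0^TD+\|R\|_{L^{3/2}(0,T)}\le CN(0).
\end{equation}
Since $R\le C(1+E)$, inequality \eqref{energy} gives $E(t)+\int_0^t D\le C(1+E(0))$. So we may assume that $N(0)$ is as small as we like. Let $t_0,N_1\le1$ be small constants, to be chosen, and suppose that $N\le N_1$ on $[0,t_1]$, where $t_1\le t_0$.

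For $h\ge0$ define
\[
[h]_t=t^{-1/12}\Big(\int_0^th(t')^4\,t'^{4/3}dt'\Big)^{1/4},\qquad I_\alpha h(t)=\int_0^t(t-t')^{-\alpha}h(t')\,dt'.
\]
Then $[t^{-1/2}]_t=C$ and $[1]_t=C\sqrt t$. Let $N^*$ and $R^*$ be the suprema of $N(t)$ and $[R]_t$ over $t\le t_1$, and let $\calD=\int_0^{t_1}D$. These numbers are finite. H\"older's inequality gives
\begin{equation}\label{holder}
I_\alpha R(t)\le Ct^{1/2-\alpha}R^*\qquad\text{for }0\le\alpha\le2/3.
\end{equation}
Also $(I_{1/2}\sqrt{RD})^2\le I_{2/3}R\cdot I_{1/3}D$ and $\|I_{1/3}D\|_{L^2(0,t)}\le Ct^{1/6}\calD$. Therefore
\begin{equation}\label{RD}
[I_{1/2}R]_t\le C\sqrt t\,R^*,\qquad[I_{1/2}\sqrt{RD}]_t\le Ct^{1/4}\sqrt{R^*\calD}.
\end{equation}

\medskip\noindent{\bf The energy.} Integrating \eqref{energy}, we get
\begin{equation}\label{Eint}
(E-L)(t)+\frac12\int_0^tD\le C\Big(N(0)+\sum\|a_i(t)\|_{L^1}+\sqrt{t_0}\,R^*\Big).
\end{equation}
By Proposition \ref{static}(i), it follows that $\calD\le C(N^*+\sqrt{t_0}\,R^*)$.

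\medskip\noindent{\bf The junctions.} Take $\delta$, $A$ and $K$ as in Proposition \ref{static}(iii) and (iv). Fix $t\le t_1$, a junction $O$ and a unit vector $X_O$, and set $\lambda=KR(t)$. For $t'\le t$ let $\vartheta=t-t'+\lambda^2$. On the three arcs ending at $O$ let
\[
g_i(s,t')=\big(X_O\cdot n_i(O(t'),t')\big)\,\eta(s/r_0)\,\vartheta^{-1/2}e^{-s^2/4\vartheta},
\]
and let $g_i=0$ on the others. This is a test family, and
\[
|\partial_t^\perp g+\partial_s^2g|+\Lambda\le C\big(\vartheta^{-1/2}+\Pi(r,\vartheta)\big),\qquad\Pi(r,\vartheta)=\min\big(r\vartheta^{-3/2},r^{-1}\vartheta^{-1/2}\big).
\]
Integrating \eqref{weak} yields
\[
|\mathbf m_O(\lambda)|\le C\Big(t^{-1/2}N(0)+I_{1/2}(R+\sqrt{RD})(t)+\int_0^t\!\!\int_\Omega\Pi(r,\vartheta)\,\hat q\,dx\,dt'\Big).
\]
We split the last integral at $r=AR(t')$. Since $\Pi\le r^{1/3}\vartheta^{-7/6}$, the inner part is at most $C(A/\lambda)^{1/3}\calM(R^{4/3}\one_{(0,t)})(t)$. The outer part is at most
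\[
P(t)=\int_0^t\!\!\int_{\{r>AR(t')\}}\Pi(r,t-t')\,\hat q\,dx\,dt'.
\]
For every $r$, the kernel $\Pi(r,\cdot)$ is decreasing and has integral $4$. By (iii), for every $h\ge0$ supported in $(0,t)$,
\[
\int_0^thP\le C\int_0^t(\calM h)(\delta R+C_\delta N).
\]
Duality and Lemma \ref{max}, with $p=4/3$ and $\alpha=-4/9$, give $[P]_t\le C[\delta R+C_\delta N]_t$.

By (iv) and $\lambda=KR(t)$, we obtain at time $t$
\[
R\le C_KN+C\Big(t^{-1/2}N(0)+I_{1/2}(R+\sqrt{RD})+P+(A/K)^{1/4}\calM(R^{4/3}\one_{(0,t)})^{3/4}\Big).
\]
Take the norm $[\,\cdot\,]_t$. Using \eqref{RD} and Lemma \ref{max} with $p=3$ and $\alpha=4/3$, we get
\[
R^*\le CN(0)+C_{K,\delta}\sqrt{t_0}\,N^*+C\big(\delta+(A/K)^{1/4}+\sqrt{t_0}\big)R^*+Ct_0^{1/4}\sqrt{R^*\calD}.
\]
We now fix $\delta$ small, which determines $A$, and then fix $K$ large. For all small $t_0$ we conclude that
\begin{equation}\label{Rstar}
R^*\le C\big(N(0)+\sqrt{t_0}\,N^*\big),\qquad\calD\le CN^*.
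\end{equation}

\medskip\noindent{\bf The arcs.} Fix $t\le t_1$ and an arc $\gamma^i$, of length $l(t')$. Let $\hat g_0\in C_c^\infty(0,1)$ satisfy $|\hat g_0|\le1$. Let $\hat g$ solve the heat equation on $\rr$ whose initial value is the odd $2$-periodic extension of $\hat g_0$. Put
\[
g_i(s,t')=\hat g\Big(\frac s{l(t')},\int_{t'}^tl^{-2}\Big),
\]
and let $g$ vanish on the other arcs. This is a test family with $X_O=0$. It satisfies $|g|\le1$ and $|\partial_t^\perp g+\partial_s^2g|+\Lambda\le C(t-t')^{-1/2}$. By \eqref{weak}, \eqref{holder} and \eqref{Rstar},
\[
\Big|\int g_ia_i\,ds\Big|(t)\le C\Big(N(0)+I_{1/2}R(t)+\int_0^t\sqrt{RD}\Big)\le C\big(N(0)+\sqrt{t_0}\,N^*\big).
\]
Take the supremum over $\hat g_0$. Lemma \ref{slice} and \eqref{Eint} then give
\[
N(t)\le C\big(N(0)+\sqrt{t_0}\,N^*+R(t)^2\big).
\]
If $N_1$ is small, the last term is absorbed by Proposition \ref{static}(ii). If $t_0$ is small too, we obtain $N^*+R^*+\calD\le CN(0)$.

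Since $N$ is continuous and $N(0)$ is small, we may take $t_1=\min(t_0,T)$. H\"older's inequality gives $\|R\|_{L^{3/2}(0,t_1)}\le CR^*$. Repeating the argument finitely many times proves \eqref{goal}.

\medskip\noindent{\bf From $\Theta$ to $|u-u_0|$.} Clearly $N(0)\le CN_0$. So \eqref{goal} and Proposition \ref{static}(i) bound $|E-L|$ and $\int\Theta$ by $CN_0$. Let $\varphi:\rr^m\to[0,\infty)$ equal $|u-c_j|$ near each well and be smooth and positive elsewhere. Kato's inequality, (W1) and \eqref{grad} give
\[
(\partial_t-\Delta)\varphi(u)\le\ep^{-2}\big(-c\,\varphi(u)+CW(u)\big).
\]
The flux through $\partial\Omega$ is $O(1/\ep)$. Hence
\[
\ep^2\frac d{dt}\int\varphi(u)\le-c\int\varphi(u)+C\ep(1+E),
\]
and so $\int\varphi(u)\le CN_0$. Since $|u-u_0|\le C(\Theta+\varphi(u))$, the theorem follows.\qed

\section{Proof of Theorem \ref{drag}}\label{pf2}

Throughout this section $\varrho=\ep^{3/4}$ and $\theta=\eta(r/\varrho)$. Along a minimizing connection, $f_i(\zeta_i)'=e_1(\zeta_i)=|\zeta_i'|^2$. So the normalization in (W4) means that
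\begin{equation}\label{center}
\int_\rr\big(f_i(\zeta_i)-\sigma_i\one_{\{z>0\}}\big)dz=0.
\end{equation}
Consequently, the boundary term in \eqref{ibp} is $O(\ep^2)$ for every fixed smooth $Y$. Also, the functions $a_i$ associated with $\phi_\ep$ are $O(\ep^2)$ in $L^1$.

\medskip\noindent{\bf The data.} For fixed profiles $U_O$ we have
\begin{equation}\label{Ev}
\|v_\ep-\phi_\ep\|_{L^1(\Omega)}=O(\varrho^2),\qquad E_\ep(v_\ep)=L+\ep\sum_O\calE(U_O)+o(\ep).
\end{equation}
Indeed, for $r<3\varrho$ the arcs are within $C\varrho^2$ of their tangents. Replacing $v_\ep$ there by the rescaled $U_O$ therefore changes the energy by $O(\varrho^3/\ep)=o(\ep)$. For $r>3\varrho$ we integrate in normal coordinates, and the terms of order $\ep$ vanish by (W4).

Let $U^K$ minimize the energy on the disc $B_K$ with boundary values $\bar\phi$, and extend it by $\bar\phi$. By (W2) and elliptic estimates, $|U^K|+|\nabla U^K|\le C$. Any profile can be cut off to $\bar\phi$ at small cost, so $\calE(U^K)\to e_O$ as $K\to\infty$. Proposition \ref{static}(i), applied to the corresponding $v_\ep$, shows that $e_O>-\infty$. Letting $K\to\infty$ slowly as $\ep\to0$ gives data that satisfy \eqref{data} and \eqref{opt}.

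Now take any such data. By \eqref{goal}, the quantities $N$, $\int D$ and $\|R\|_{L^{3/2}}$ are $O(\ep)$. By Lemma \ref{basic}, $R\le C\sqrt\ep$. Call a function of $t$ \emph{negligible} if its $L^1(0,T)$ norm is $o(\ep)$, and write $\simeq$ for equality up to such a function. By the $L^{3/2}$ bound, a function is negligible if it is $O(R)$ and is uniformly $o(\ep)$ on each set $\{t:R\le A\ep\}$. Thus, by Lemma \ref{basic},
\begin{equation}\label{negl}
\int_{S\cap\{r>\varrho\}}\frac\Theta r\simeq0,\qquad\int\omega\Theta\simeq0,\qquad\sup_t\ \varrho\int_{\{r<3\varrho\}}e=o(\ep).
\end{equation}
For the second relation, note that the proof of \eqref{far} works on $\{\omega>\beta'\}$ for every $\beta'\in(0,\beta)$, and gives $\int\omega\Theta\le\beta'N+C_{\beta'}R^2$.

In particular, in an integral $\int\chi_iF_i\Psi$ with a fixed Lipschitz $\Psi$, only the values of $\Psi$ on $\gamma^i$ matter, up to a negligible error. This includes the points of $\calC_i$ over a prolongation, since they lie within $C|z|$ of the end of the arc.

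\medskip\noindent{\bf The energy of a junction.} Let $J_O$ be the part of $J$ that comes from $B_\varrho(O)$. Define
\begin{gather*}
\calF=E-L-\sum_i\int\kappa_ia_i-\ep\sum_Oe_O,\qquad\calF_O=\int_{B_\varrho(O)}q-J_O-\ep e_O,\\
\calG=\int_{\{r>\varrho\}}q+\sum_O|\calF_O|.
\end{gather*}
By \eqref{ibp}, \eqref{xi} and \eqref{negl}, $\calF\simeq\int_{\{r>\varrho\}}q+\sum\calF_O$. We claim that the negative part of $\calF_O$ is negligible, so that
\begin{equation}\label{FG}
\calG\simeq\calF.
\end{equation}
Clearly $\calF_O=O(R)$. Along any sequence with $\ep\to0$ and $R\le A\ep$, the maps $u(O+\ep\,\cdot)$ subconverge locally uniformly to a Lipschitz map $U$. Let $Q(U)$ and $J(U)$ be computed with $\ep=1$ on the tangent half-lines. By \eqref{far} and lower semicontinuity, $Q(U)+\int_S\Theta<\infty$ and
\[
\liminf\calF_O/\ep\ge Q(U)-J(U)-e_O.
\]
We must show that the right side is nonnegative.

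Consider the triangles $\Delta_K=\{x:x\cdot\tau_i<K\text{ for all }i\}$. Choose $K\to\infty$ such that $\int_{\partial\Delta_K}(q+\one_S\Theta)=o(1/K)$. The divergence theorem gives
\[
\int_{\Delta_K}e_1(U)-K\sum\sigma_i\to Q(U)-J(U).
\]
Here the boundary term is $O(\int_{\partial\Delta_K}\omega\Theta)=o(1)$, by the one-dimensional inequality used for \eqref{hardy}.

On $\partial\Delta_K\cap S$ we have $U-\bar u_O\to0$ in $H^1$. On the segment $\partial\Delta_K\cap\calC_i$ we have $\int(e-\partial_zf_i)\to0$. So the energy of the segment tends to $\sigma_i$, and on it $U$ stays away from the other wells. Centre the segment at a point where $f_i=\sigma_i/2$. Every local limit then satisfies $e=\partial_zf_i$ and joins $c_i^-$ to $c_i^+$, so it is a translate of $\zeta_i$. No energy is lost in the limit. By (W1), there are therefore shifts $y_i$ such that $U-\zeta_i(\cdot-y_i)\to0$ in $H^1$ of the segment. Since $\int_{\partial\Delta_K}\omega^2e=o(1/K)$, we have $y_i^2=o(K)$.

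Outside $\Delta_K$, replace $U$ by $\bar\phi$ with $\zeta_i(z)$ changed to $\zeta_i(z-y_i(2-s/K)_+)$. Correct the mismatch on $\partial\Delta_K$ in a collar of unit width. The shifts cost energy $O(y_i^2/K)$ and the correction costs $o(1)$. We obtain junction profiles with $\calE\to Q(U)-J(U)$. This proves the claim.

\medskip\noindent{\bf The vector fields.} We choose $X^0$ in \eqref{field} so that $G_i-X^0\cdot n_i$ vanishes to second order at the junctions.

For $B$, take $X^0=O'+\mu\,(x-O)^\perp$ near $O$, where $\mu=\partial_s\kappa_i+\kappa_i\,O'\cdot\tau_i$. This number is the angular velocity of the tangents at $O$, so it does not depend on $i$. This choice of $B$ is allowed in Section \ref{pf1}.

For the given family $g$, take
\[
X^0=\big(1+O'\cdot(x-O)\big)X_O+\mu\,(x-O)^\perp,\qquad\mu=\partial_sg_i-\det(O',X_O).
\]
Here $\mu$ does not depend on $i$, by hypothesis. Constants may now depend on $g$.

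With these choices, both pairs $(\varphi,M)=(0,\nabla B)$ and $(\varphi,M)=(B\cdot X,\nabla X-X\otimes B)$ are Lipschitz. In both cases $M(O)$ is antisymmetric, so $M(O):\bT=0$.

\medskip\noindent{\bf The stress terms.} Let $Y_i$ be the field \eqref{YB} or \eqref{YX} that belongs to the pair. By \eqref{Y}, $Y_i(O)=\varphi(O)n_i$. With $O$ denoting the nearest junction, Lemma \ref{point} and the definition of $q$ give
\begin{align*}
\varphi e+M:\bT={}&\varphi(O)\theta q+\sum\chi_i\big(Y_i+\varphi(O)\theta(\tilde\xi_i-n_i)\big)\cdot\nabla f_i\\
&+O\big(q\one_{\{r>\varrho\}}+\varrho\,e\one_{\{r<3\varrho\}}\big).
\end{align*}
Apply \eqref{ibp}. Up to a negligible error, the terms containing $\nabla\chi_i$ give $-\sum\varphi(O)J_O$. The terms containing $\nabla\theta$ are controlled by the second part of \eqref{hardy}. The terms containing $\theta\dv(\tilde\xi_i-n_i)$ are $O(\varrho^2)$. Thus
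\begin{equation}\label{stress2}
\int(\varphi e+M:\bT)\simeq\sum_i\int_{\gamma^i}\sigma_iY_i\cdot n_i-\sum_i\int a_i\dv Y_i|_{z=0}+\ep\sum_Oe_O\varphi(O)+O(\calG).
\end{equation}
On the arc, $\dv Y$ equals $-\partial_s^2\kappa-\partial_s(b\kappa)$ for \eqref{YB}, and $-\partial_s^2g+\partial_s(bg)-\kappa^2g$ for \eqref{YX}.

\medskip\noindent{\bf The time derivatives.} Let $\Psi=\theta\,X_O\cdot(x-O)$. Since $B-O'=O(r)$, we have $|\dot\theta|\le C$ and $|\Psi|+|\dot\Psi|\le C\varrho$. By \eqref{loc}, \eqref{negl} and $\int D=O(\ep)$,
\[
\int_0^t\!\!\int\ep\dot u\cdot(\nabla\Psi\cdot\nabla u)=o(\ep).
\]
Next, $X-\nabla\Psi=(1-\theta)X-X_O\cdot(x-O)\,\nabla\theta+O(\varrho\one_{\{r<3\varrho\}})$. In $\calC_i$ the radial direction is $\tau_i+O(\omega+r)$. So Lemma \ref{point} gives
\[
\frac1\ep\int\Big|\ep(X-\nabla\Psi)\cdot\nabla u-(1-\theta)\sum\chi_iw_ig_ip_i\Big|^2\le C(\calG+\varrho^2).
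\]
Repeat the derivation of \eqref{kin} with $(1-\theta)\chi_i$ in place of $\chi_i$. The terms with derivatives of $\chi_i$ are now negligible. In the others, dropping $\theta$ costs $O(\varrho^2)$. We obtain, uniformly in $t$,
\begin{equation}\label{kin2}
\begin{split}
\int_0^t\!\!\int\ep\dot u\cdot(X\cdot\nabla u)={}&\sum\int g_ia_i\Big|_0^t-\sum\int_0^t\!\!\int a_i\big(\partial_t^\perp g+\partial_s(bg)-\kappa^2g\big)\\
&+O\Big(\int_0^t\sqrt{\calG D}\Big)+o(\ep).
\end{split}
\end{equation}
The same holds for $X=B$, with $g=\kappa$.

\medskip\noindent{\bf Conclusion.} Near a boundary end, $\partial_tz+B\cdot\nabla z$ is a smooth function of $(s,t)$ that vanishes on the arc. So it is $O(d^2)$, and the boundary term in \eqref{dE} is $O(\ep^2)$. Insert \eqref{stress2} and \eqref{kin2} in \eqref{dE}. Apart from $\sum\int\kappa_ia_i\big|_0^t$, the terms linear in $a_i$ cancel, because $\partial_t^\perp\kappa=\partial_s^2\kappa+\kappa^3$.

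By \eqref{opt} and \eqref{center}, $\|a_i(0)\|_{L^1}=o(\ep)$ and $\calF(0)\le o(\ep)$. Using Young's inequality and \eqref{FG}, we get
\[
\calF(t)\le o(\ep)+C\int_0^t\calG\le o(\ep)+C\int_0^t\calF_+.
\]
Gronwall's lemma gives $\sup\calF_+=o(\ep)$. Hence $\int_0^T(\calG+\sqrt{\calG D})=o(\ep)$.

Finally, insert \eqref{stress2} and \eqref{kin2} in \eqref{mom}. We claim that the boundary term of \eqref{mom} is negligible. Once this is known, we obtain
\[
\sum\int g_ia_i\Big|_t=\int_0^t\Big(\sum\int(\partial_t^\perp g_i+\partial_s^2g_i)a_i+\ep\sum_Oe_O\,O'\cdot X_O\Big)dt'+o(\ep),
\]
which is \eqref{lin}.

To prove the claim, note that the boundary term is always $O(\ep)$. Outside a set of times whose measure tends to zero, we have $\calG=o(\ep)$ and $D\le1$. So it suffices to consider a sequence of such times. Rescale by $\ep$ at a boundary end. The rescaled Laplacians are bounded in $L^2_{loc}$ up to the boundary, so along a subsequence the maps converge weakly in $H^2_{loc}$ and the normal derivatives converge in $L^2_{loc}$ of the boundary. By \eqref{coer}, the limit is independent of the direction $\tau_i$. By its boundary values and transversality, it equals $\zeta_i(z)$. On $\partial\Omega$ we have $X\cdot n_i=c_*z+O(z^2)$ for some bounded $c_*(t)$, and $\ep\nabla\phi_\ep$ decays exponentially at scale $\ep$. Hence the boundary term, divided by $\ep$, converges to a multiple of $\int z|\zeta_i'|^2dz=0$.\qed

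\section{Proof of Corollaries \ref{cor1} and \ref{cor2}}\label{pfcor}

\noindent{\bf Proof of Corollary \ref{cor1}.}
The data $\psi_\ep=(1-\eta(r/(r_0\ep)))\,\phi_\ep(\cdot,0)$ satisfy \eqref{data} and $N_0=O(\ep)$. The upper bound is Theorem \ref{main}. The lower bound follows from \eqref{grad}, since $u_0$ jumps across the arcs.

Let $(x_\ep,t_\ep)\to(x,t)$, with $t>0$ and $x\in\Omega\setminus\calT(t)$. By \eqref{goal} and Proposition \ref{static}(i), the energy in a fixed neighbourhood of $x$ is $O(\ep)$ at all times near $t$. Hence $\iint\ep|\partial_tu|^2=O(\ep)$ there as well. The parabolic rescalings by $\ep$ at $(x_\ep,t_\ep)$ therefore subconverge to a solution $U$ on $\rr^2\times(-\infty,0]$ with bounded energy and $\partial_tU\in L^2$.

Any limit of translates of $U$ by points $(x_k,t_k)$ with $t_k\to-\infty$ is a stationary solution of finite energy. By the Pohozaev identity it satisfies $\int W=0$, so it is a constant well. Thus $U(\cdot,t')$ tends uniformly to a single well as $t'\to-\infty$. Small balls around a well are invariant by (W1), so $U$ equals that well. This shows that the distance from $u_\ep$ to the set of wells tends to zero locally uniformly. The $L^1$ convergence identifies the well.\qed

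\medskip\noindent{\bf Proof of Corollary \ref{cor2}.}
Conditions (W1)--(W3) are immediate; the surface tensions are equal by symmetry. The solution $u_*$ goes back to \cite{KS}, and the identity below is a form of the calibration of Geng \cite{Ge}. Let $\Psi(u)=\frac23u+\frac16\overline u^2-\frac13|u|^2u$. Expanding the squares gives
\[
e_1(U)=\tfrac13\big|2\partial U-1+|U|^2\big|^2+\tfrac16\big|2\bar\partial U-\overline U+U^2\big|^2+\dv\Psi(U)-\tfrac13\det\nabla U,
\]
where $\partial,\bar\partial$ are the Wirtinger derivatives.

Apply this to maps that depend only on $x_2$. It shows that $\zeta(z)=-\frac12+i\frac{\sqrt3}2\tanh(\frac{\sqrt3}2z)$ is, up to translation, the only minimizing connection between its limits, and that $\sigma=\sqrt3/2$. By symmetry, (W4) holds.

Both squares vanish for $u_*=\nabla\log\sum e^{c_j\cdot x}$, because $c_j^2=\overline{c_j}$. For every junction profile, $\int_{B_K}\det\nabla U$ tends to the area $3\sqrt3/4$ of the triangle $c_1c_2c_3$. Moreover, $\Psi(c_j)=c_j/2$ and $\mathrm{Re}\,\Psi(\zeta)\equiv-1/4$. So the flux of $\Psi(U)$ through $\partial B_K$ is $3\sigma K+o(1)$. Hence $e_O=\calE(u_*)=-\sqrt3/4$. By \eqref{Ev}, the data $v_\ep(\cdot,0)$ satisfy \eqref{opt}.

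Suppose that $\|u_\ep-v_\ep\|_{L^1(\Omega\times(0,T))}=o(\ep)$ along a sequence. By \eqref{center} and \eqref{Ev}, $h_i^\ep\to0$ in $L^1(ds\,dt)$. Use \eqref{lin} at time $T$, with $X_O=(T-t)O'(t)$ and $g_i=(X_O\cdot n_i(O))\,\eta(s/r_0)$. We get
\[
\int_0^T(T-t)|O'|^2dt=0,
\]
a contradiction.

Suppose instead that $\sup|u_\ep-v_\ep|\to0$ along a sequence. Then $u_\ep$ is close to $u_0$ wherever $d\ge C\ep$. There, by (W1), $|u_\ep-u_0|^2$ is a subsolution for the operator $\partial_t-\Delta+c\ep^{-2}$. The initial and boundary data differ from $u_0$ by at most $Ce^{-cd/\ep}$. Comparison on the cylinders $B_{d/2}(x)\times(t-cd,t]$ gives $|u_\ep-u_0|\le Ce^{-cd/\ep}$. Hence $|u_\ep-v_\ep|\le\min(o(1),Ce^{-cd/\ep})$. The integral of the right side is $o(\ep)$, which we have just excluded.\qed

\section{Further Comments}\label{fin}

We close with three questions that are not settled here.
\begin{enumerate}
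\item{\bf A corrected uniform approximation.} Theorem \ref{drag} describes the displacement only weakly. If the connections and the junction profile are nondegenerate, we expect $u_\ep$ to be uniformly close to the ansatz \eqref{v} built on the network displaced according to \eqref{lin}.
\item{\bf Higher dimensions and degenerate wells.} For its class of potentials, the rate $\ep^{1/2}$ of \cite{FM} also covers double bubbles in $\rr^3$ and degenerate wells. Our results do not. We used the dimension and (W1) in \eqref{far}, and we used that the junctions are points.
\item{\bf Singular times.} Our constants depend on the smoothness of the flow on $[0,T]$. We do not know the rate for initial triods that violate Herring's condition, or after a change of topology.
\end{enumerate}

\end{document}
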